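\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmM}{Main Theorem}
\newtheorem*{thmP}{Main Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\Sh}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\poly}{\mathrm{Poly}}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\ol}{\overline}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
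\newcommand{\De}{\Delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[An absolute retract model]{A cell-like map of the connectedness locus onto an absolute retract}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F20, 37F46; Secondary 54C55, 57N60}
\keywords{Complex dynamics; connectedness locus; laminations; parapuzzle; cell-like map}

\begin{abstract}
In every degree $d$ we map the connectedness locus onto a space of
laminations. We prove that all fibers are cell-like and that the image is an
absolute retract of dimension exactly $d-1$. The main tool is a
phase--parameter homeomorphism for all critical points at once. It shows in
particular that suitable parapuzzle pieces in $\C^{d-1}$ are closed balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

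Standard objects of polynomial dynamics are used without comment: the filled
Julia set $K_f$, the Julia set $J_f$, the Green function $G_f$, the B\"ottcher
coordinate $\phi_f$, and external rays.

Fix $d\ge2$ and let $\poly_d\cong\C^{d-1}$ consist of the monic centered
polynomials of degree $d$. Write $G(f)$ for the largest value of $G_f$ at a
critical value of $f$. This function is continuous and proper \cite{BH}, and
its zero set is the \emph{connectedness locus} $\Cc_d$. A nonempty compactum is
\emph{cell-like} if all its maps to absolute neighborhood retracts (ANRs) are
null-homotopic. Such a compactum is connected and has the \v Cech cohomology of
a point. A subset of $\R^N$ is \emph{cellular} if it is the intersection of a
sequence of closed $N$-balls, each in the interior of the previous one.

The Mandelbrot set $\Cc_2$ is understood through its map to the pinched disk
of Douady, Hubbard and Thurston \cite{DH,Thu}. This map faithfully reflects the
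global structure of $\Cc_2$ for three reasons. Parapuzzle pieces are disks, the
fibers are cell-like, and the model is contractible and locally contractible.
All three facts rest on plane topology. In higher dimensions even a map with
connected fibers need not preserve cohomology, and it may raise dimension.

For $d\ge3$ the basic global result is that $\Cc_d$ is cellular. It is due to
Branner and Hubbard \cite{BH} for $d=3$ and to Lavaurs \cite{Lav} in general;
see also \cite{DP}. Much of the finer quadratic picture is known to fail. The
cubic locus is not locally connected \cite{Lav}, combinatorial rigidity is
false \cite{Hen}, and the straightening maps of Inou and Kiwi \cite{IK} are
often discontinuous \cite{Ino}. Because of the last fact, topological
properties of $\Cc_d$ cannot simply be transported to its small copies. Shen
and Wang \cite{SW} proved that the primitive copies are connected. Rigidity of
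finitely renormalizable maps is established in \cite{KvS,GP}, and the unions of
adjacent hyperbolic components called molecules are studied in \cite{LP,GZ}.

On the combinatorial side, Kiwi \cite{Kiw01,Kiw05} characterized rational
laminations and related them to critical portraits. Parts of $\Cc_d$ are
modeled in \cite{BOPT}. Blokh, Oversteegen, Timorin and Wang \cite{BOTW}
constructed a continuous map $\eta_3$ of all of $\Cc_3$ to a locally connected
combinatorial space, and proved that its fibers are connected with one possible
exception. Their paper is the starting point of ours. It leaves open the
topological type of the model, the topology of the fibers beyond
connectedness, and the higher degrees.

We now define our model. Let $\si(\theta)=d\theta$ act on $\R/\Z$. For
$f\in\Cc_d$, the \emph{rational lamination} $\la(f)$ identifies rational angles
whose rays land together. By a \emph{class of $f$} we mean an equivalence class
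of $\la(f)$ that eventually maps to a periodic one with at least two angles.
The common landing point is the \emph{vertex} of the class, and the
complementary arcs of the class in $\R/\Z$ are its \emph{sides}.

\begin{dfn}[Webs]\label{d:web}
A family $D$ of classes \emph{approaches} a side $(\al,\be)$ if, for every
$\e>0$, some class in $D$ meets both $(\al,\al+\e)$ and $(\be-\e,\be)$. A
\emph{web} of $f$ is a union of finitely many grand orbits of classes that
approaches every side of each of its classes. Let $\La(f)$ be the union of all
webs of $f$. Set
$$X_d=\{\La(f)\mid f\in\Cc_d\},\qquad \pi:\Cc_d\to X_d,\quad \pi(f)=\La(f),$$
and give $X_d$ the quotient topology.
\end{dfn}

For example, the classes that cut out a Yoccoz puzzle with shrinking pieces
form a web. At the other extreme, $\La(f)$ is empty on the main cardioid and on
all its iterated satellites. Since $\La(f)$ depends only on $\la(f)$, the set
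$X_d$ can be described without polynomials by \cite{Kiw01}. So can its topology
(Corollary \ref{c:comb}). For $d=3$ the map $\pi$ refines $\eta_3$ (Remark
\ref{r:botw}).

\begin{thmP}
Show that, in every degree, the combinatorial model captures the global
topology of $\Cc_d$ as it does for $d=2$, and find the homotopy type and the
dimension of the model.
\end{thmP}

\begin{thmM}
Let $d\ge2$.
\begin{enumerate}
\item The space $X_d$ is a compact absolute retract of covering dimension
$d-1$. In particular, it is contractible and locally contractible.
\item Every fiber of $\pi$ is cell-like and has arbitrarily small cell-like
neighborhoods in $\Cc_d$.
\item For every $f\in\Cc_d$, the set $\{g\in\Cc_d\mid\La(g)\supset\La(f)\}$ is
cellular in $\poly_d$.
\item Every stretching ray accumulates in a single fiber of $\pi$. The resulting
extension $\poly_d\to X_d$ of $\pi$ is continuous, and for each $r>0$ it maps
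the $(2d-3)$-sphere $\{G=r\}$ onto $X_d$.
\end{enumerate}
\end{thmM}

The proof rests on Theorem \ref{t:compare}. That theorem identifies a region of
parameter space, cut by the conditions that critical values lie on given rays,
with a Hurwitz space cut in the same way. In one-parameter families this is the
parapuzzle correspondence of Douady--Hubbard and Yoccoz \cite{DH,Hub}. With
several parameters we build it by induction on the number of critical values
that are off the rays. A fiber of $\pi$ is then approximated by a ball with
finitely many wakes removed, and we show that the wakes can be collapsed one at
a time.

Several ingredients have known relatives. Theorem \ref{t:closed} is akin to the
compactness theorem of \cite{IK}. Lemma \ref{l:trans} uses Thurston's
contraction principle in the manner of Epstein \cite{Eps} and Levin \cite{Lev}.
The balls of polynomials in Section \ref{s:plaques}, with other cell
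structures, are studied by Dougherty and McCammond \cite{DM}. Horseshoe
arguments like that in Lemma \ref{l:free} appear in \cite{LP,GZ} for
postcritically finite maps.

\begin{remark}
No rigidity statement is used or proved here. We do not describe the inner
structure of the fibers, and we do not decide whether $\Cc_d$ is path connected.
\end{remark}

\section{Laminations}\label{s:lam}

We use the following facts from \cite{Kiw01}. The relation $\la(f)$ is closed
in $(\Q/\Z)^2$. Its equivalence classes are finite and pairwise unlinked. The
map $\si$ takes each of them onto an equivalence class and sends consecutive
angles to consecutive angles. It is injective on a class unless the vertex is a
critical point; in that case the class is called \emph{critical}. Thus a side
$E=(\al,\be)$ of a class $S$ determines the side $\si_*E=(\si\al,\si\be)$ of
$\si S$. A \emph{chord} is a pair of distinct equivalent angles. A chord
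$\{\al+s,\be-t\}$ with small $s,t>0$ is said to be \emph{parallel} to $E$.

\begin{lem}\label{l:pull}
Let $(\al,\be)$ be a side of a class. If $s,t>0$ are small enough and
$\{\si\al+s,\si\be-t\}$ is a chord, then $\{\al+s/d,\be-t/d\}$ is a chord.
\end{lem}

\begin{proof}
The angle $\al+s/d$ is equivalent to some preimage of $\si\be-t$. As $s,t\to0$,
any limit of these preimages is a preimage of $\si\be$ that lies in $[\al,\be]$
and is equivalent to $\al$. It can only be $\be$.
\end{proof}

Hence a union of grand orbits approaches $E$ if and only if it approaches
$\si_*E$. Also, it approaches a periodic side as soon as it contains one
sufficiently close parallel chord. Note finally that if $D$ approaches $E$, and
$D'$ approaches all sides of all classes in $D$, then $D'$ approaches $E$.

Call a web \emph{free} if it has no critical classes. Let $\La^\circ(f)$ be the
union of the free webs of $f$.

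\begin{lem}\label{l:free}
For every web $D$ there is a free web that approaches all sides of all classes
in $D$.
\end{lem}

\begin{proof}
There are finitely many periodic sides in $D$. For each such side
$E=(\al,\be)$, choose a class in $D$ with a close parallel chord, and let $E^*$
be its side containing $\al$. The endpoints of $E^*$ are $\al+s_E$ and
$\be-t_E$. Let $B_E$ be the box of all pairs $\{\al+s,\be-t\}$ with
$0\le s\le s_E$ and $0\le t\le t_E$. Its corners $(0,0)$ and $(s_E,t_E)$ are
chords in $D$. Let $E^+$ be a periodic iterate of $E^*$.

Pull $B_{E^+}$ back many times around the cycle of $E^+$, then along the orbit
of $E^*$, and then at least once around the cycle of $E$. We get an affine
contraction of $B_{E^+}$ into the interior of $B_E$. By Lemma \ref{l:pull}, it
takes chords to chords. Going twice around a cycle of the map $E\mapsto E^+$
gives a homothety $A$, with positive ratio, of some $B_E$ into its interior.
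Its fixed point $Z$ is a pair of periodic angles. The $A$-orbits of the two
corners are chords in $D$ converging to $Z$ from opposite sides. Therefore $Z$
is a class, and $D$ approaches both its sides.

Lengthening the last pullback moves $Z$ toward the corner $(0,0)$, so there are
infinitely many choices of $Z$. Take one whose grand orbit has no critical
class. Do this for each cycle of $E\mapsto E^+$, and let $D'$ be the union of
the chosen grand orbits. Then $D'$ approaches one side in each cycle. If $D'$
approaches $E^+$, then it approaches $E^*$ and hence $E$. So $D'$ approaches all
sides in $D$. It follows that it also approaches its own sides.
\end{proof}

\begin{lem}\label{l:contain}
If every class in $\La^\circ(f)$ consists of $\la(g)$-equivalent angles, then
$\La(f)\subset\La(g)$.
\end{lem}

\begin{proof}
Let $E$ be a side of $S\in\La(f)$. By Lemma \ref{l:free}, parallel chords of $g$
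converge to the endpoints of $E$, so these are $\la(g)$-equivalent. As classes
are finite and unlinked, no angle of $E$ is $\la(g)$-equivalent to them. Thus
$S$ is a class of $g$, and webs of $f$ are webs of $g$.
\end{proof}

\section{Shielded and guarded systems of rays}\label{s:systems}

In this section Julia sets may be disconnected.

\begin{dfn}[Systems]
A \emph{star} is a finite set of at least two rational angles. A \emph{system}
is a finite, possibly empty, family $\De$ of disjoint unlinked stars such that
$\si$ maps each of them bijectively onto a member of $\De$. A polynomial $f$
\emph{realizes} $\De$ if the rays of each star contain no precritical points and
land at a common \emph{vertex}, the vertices are distinct and noncritical, and
the periodic ones are repelling. Let $\U(\De)$ be the set of such $f$.
\end{dfn}

The set $\U(\De)$ is open, and over it the rays and vertices move
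holomorphically \cite[Lemma B.1]{GM}. Write $S_f$ for the union of the rays of
$S$ and their vertex, and $\De_f$ for the union of all $S_f$. The components of
$\C\setminus\De_f$ are the \emph{faces}. A \emph{region} is a component of the
complement of some of the sets $S_f$. The angles of the rays in a region do not
depend on $f$. Let $N(S)=N_\De(S)$ be the region formed by $S_f$ and the faces
adjacent to it. It is simply connected.

\begin{lem}\label{l:region}
For a region $R$ the following are equivalent: $(a)$ it contains no critical
point; $(b)$ $f$ is injective on $\ol R$; $(c)$ $\si$ is injective on the
closure of the set of angles of $R$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the image of the stars that bound $R$. The components of
$\Sigma$ and of $\C\setminus\Sigma$ form a tree under adjacency, and the same
holds for $f^{-1}(\Sigma)$. Under $(a)$, each component of
$R\setminus f^{-1}(\Sigma)$ is mapped homeomorphically together with its
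boundary. The map of trees is then locally injective on the subtree
corresponding to $\ol R$, hence injective. This gives $(b)$, which gives $(c)$.
The number of preimages in $R$ is constant on each component of
$\C\setminus\Sigma$. Under $(c)$, looking near infinity shows that it is at most
one. This gives $(a)$.
\end{proof}

This proof does not use that the periodic vertices are repelling.

\subsection{Shielded systems}

\begin{dfn}
A system $\De$ is \emph{shielded} for $f\in\U(\De)$ if, for each $S\in\De$, the
branch of $f^{-1}$ taking $(\si S)_f$ to $S_f$ extends to $N(\si S)$. Let
$\Sh(\De)$ be the set of such $f$.
\end{dfn}

The image of this branch meets no other star, so it lies in $N(S)$. Let $q$ be a
common period of the periodic angles in $\De$. For periodic $S$ we get a branch
$\ga_S:N(S)\to N(S)$ of $f^{-q}$. Here $N(S)\ne\C$, so the iterates of $\ga_S$
converge to the vertex, uniformly on compact sets.

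\begin{lem}\label{l:bdry}
The boundary of $\ga_S(N(S))$ meets no periodic star.
\end{lem}

\begin{proof}
Suppose it contains a point $z$ of a periodic star $S'_f$. Then $f^q(z)$ lies in
$S'_f\cap\partial N(S)$. So $S'\ne S$, and $V=N(S)\cap N(S')$ is a face. Since
$f^q$ is injective near $z$, the branches $\ga_S$ and $\ga_{S'}$ agree on an open
subset of $V$, hence on $V$. They map $V$ into itself, and their iterates
converge to two different vertices. This is absurd.
\end{proof}

\begin{thm}\label{t:closed}
The set $\Sh(\De)$ is closed in $\poly_d$.
\end{thm}

\begin{proof}
Let $f_l\in\Sh(\De)$ converge to $f$. Take a periodic star $S$ and
$\theta\in S$. Write $N_l$ and $\ga_l$ for $N(S)$ and $\ga_S$ in the plane of
$f_l$.

(1) \emph{The ray $\theta$ survives.} The maps
$\psi_l(w)=\phi_{f_l}^{-1}(e^{w+2\pi i\theta})$ send a fixed half-strip around
the far end of $\R_+$ into $N_l$. The rule $\psi_l(w/d^q)=\ga_l\psi_l(w)$ extends
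them to a fixed neighborhood of $\R_+$ that contains a sector at $0$. Since
$G_{f_l}\psi_l(w)=\operatorname{Re}w$, they form a normal family. So the ray
$\theta$ of $f$ has no precritical points. It therefore lands at a repelling or
parabolic fixed point $x$ of $f^q$ \cite{DH}.

(2) \emph{Some disk $B\ni x$ lies in $N_l$ for all large $l$.} Any disk around
$x$ meets the ray $\theta$ of $f_l$ for large $l$, hence meets $\ga_l(N_l)$. If
the claim fails, then along a subsequence there are points
$z_l\in\partial\ga_l(N_l)$ tending to $x$. For a fixed multiple $j$ of $q$, the
point $f_l^j(z_l)$ lies on a closed periodic ray of $\De$, and it tends to $x$.
Let $z'_l$ be its $f_l^j$-preimage on the same closed ray.

We claim that $z'_l\to x$. This is clear if $f_l^j(z_l)$ is the vertex.
Otherwise, $f_l^j(z_l)=\psi'_l(t_l)$, where $\psi_l'$ parameterizes that ray as
in (1) and $t_l\to0$. Any limit of the maps $w\mapsto\psi_l'(t_lw)$ takes values
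in $K_f$ and sends $1$ to $x\in J_f$. It is constant by the open mapping
theorem, which proves the claim. Now $f^j$ is injective near $x$, so $z_l=z_l'$
for large $l$. This contradicts Lemma \ref{l:bdry}.

(3) \emph{The periodic stars are realized.} The maps $\ga_l^i|_B$ are uniformly
bounded. Letting $l\to\infty$, we get a bounded sequence of branches of $f^{-qi}$
on $B$. They preserve the ray $\theta$, so they fix $x$. This is impossible at a
parabolic point. Thus $x$ is repelling, and the landing of the ray is stable.
Two periodic rays of $\De$ therefore land together for $f$ exactly when they do
for $f_l$.

(4) \emph{The other stars are realized.} Use induction on the preperiod. Suppose
that $f$ realizes the forward orbit of $\si S$, and choose $j$ so that $\si^j\De$
consists of periodic stars. Cut $(\si S)_f$ at a high equipotential. The map
$f^j$ is univalent near the bounded part. So, for large $l$, a fixed
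neighborhood of this part meets no star of $f_l$ other than $\si S$. The inverse
branches of $f_l$ are defined there and converge to an inverse branch of $f$.
Hence $f$ realizes $S$. Distinct stars with the same image come from distinct
branches and have distinct vertices.

Thus $f\in\U(\De)$. The regions $N(\si S)$ vary continuously, and the branches
converge on them.
\end{proof}

\subsection{Guarded systems}

\begin{dfn}
A star $S$ is \emph{safe} in a system $\Ga$ if $N_\Ga(S)$ satisfies condition
$(c)$ of Lemma \ref{l:region}. A system $\Ga$ is \emph{guarded} if it consists of
classes of some polynomial in $\Cc_d$ and every star of $\si\Ga$ is safe in
$\Ga$.
\end{dfn}

\begin{lem}\label{l:exist}
Every system $\Ga_0\subset\La(f)$ is contained in a guarded system
$\Ga\subset\Ga_0\cup\La^\circ(f)$. If $\Ga_0$ lies in a free web, then $\Ga$ can
be chosen in that web.
\end{lem}

\begin{proof}
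Take a free web $D$ approaching all sides in $\Ga_0$, and add its periodic
classes to $\Ga_0$. For each cycle of periodic sides, choose a class in $D$ whose
first and last angles in one of these sides form a close parallel chord. Pull
this chord back around the cycle indefinitely. The first round gives one chord
for each side of the cycle. If the initial chords are close enough, the classes
of the first round make all periodic stars safe. Add these classes and their
forward images. The resulting system $\Ga_1$ has no new periodic stars.

Now treat the nonperiodic stars $S\in\Ga_1$ in order of increasing preperiod.
For each side of $S$, pull back a chord of a late round along the orbit of that
side. Add its class $Y$ and the forward images of $Y$. If the round is late
enough, $S$ becomes safe. Moreover, each $\si^iY$ with $i\ge1$ either belongs to
$\Ga_1$ or lies inside the region that made an earlier star safe. At the end all
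stars of $\Ga_1$ and all these $\si^iY$ are safe, so the system is guarded.
\end{proof}

\begin{lem}\label{l:guard}
Let $\Ga$ be a guarded system.
\begin{enumerate}
\item If the stars of $\Ga$ are classes of $f\in\Cc_d$, then $f\in\U(\Ga)$.
\item We have $\ol{\U(\Ga)}\subset\Sh(\si\Ga)$.
\item Let $f\in\ol{\U(\Ga)}$ and $S\in\si\Ga$. If a star $S'$ of some system
realized by $f$ has the same vertex as $S$, then $S'\subset S$.
\item If $f\in\Cc_d\cap\ol{\U(\Ga)}$, then $\si\Ga\subset\La(f)$. A polynomial
$f\in\Cc_d$ realizes $\Ga$ if and only if $\Ga\subset\La(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\De=\si\Ga$. Let $f$ be as in (1), or let $f\in\U(\Ga)$. For $S\in\De$,
consider a face of $\De$ adjacent to $\si S$ and its lift adjacent to $S$. The
lift misses $\Ga_f$, so it lies in $N_\Ga(S)$ and has no critical points by Lemma
\ref{l:region}. Thus the inverse branch extends to $N_\De(\si S)$. By the Schwarz
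lemma, periodic vertices cannot be parabolic. This proves (1), and (2) follows
from Theorem \ref{t:closed}.

(3) Both stars persist under perturbation, so we may assume that $f\in\U(\Ga)$.
Suppose that $\theta\in S'\setminus S$. As vertices are noncritical, we may pass
to an iterate and assume that $\theta$ and $S$ are periodic. For every $i$, the
angle $\si^i\theta$ lies in $N_\Ga(\si^iS)$ and in no star of $\Ga$. Let
$g\in\Cc_d$ have the stars of $\Ga$ as classes. The ray $\theta$ of $g$ lands at
a periodic point $z$ that is not a vertex, and $g^i(z)\in N_\Ga(\si^iS)$ for all
$i$. Since $g$ is injective on these regions, $z$ is periodic for $\ga_S$. But all
orbits of $\ga_S$ converge to the vertex, a contradiction.

(4) By (3), the stars of $\De$ are classes of $f$. Let $S\in\De$ be periodic and
$N=N_\De(S)$. By Lemma \ref{l:bdry}, for large $j$ the boundary of $\ga_S^j(N)$
misses $\De_f$. Then $K_f\cap\ol{\ga_S^j(N)}$ is compact in $N$, and these sets
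shrink to the vertex. So the angles of $\ga_S^j(N)$ shrink to $S$. The classes
that bound these regions lie in the grand orbit of $\De$ and approach all sides
of $S$. Hence this grand orbit is a web. If $f\in\U(\Ga)$, the remaining stars of
$\Ga$ are noncritical preimages of classes in $\De$, so they are classes in the
same web. The converse is (1).
\end{proof}

\section{Plaques}\label{s:plaques}

No iteration occurs in this section. Let $\cv(p)$ be the divisor of critical
values of $p\in\poly_k$. The Lyashko--Looijenga map $\cv$ is a finite branched
covering of the space of divisors of degree $k-1$; see \cite{DM}. In particular,
paths lift. Let $H^k$ consist of all $p\in\poly_k$ with critical values in
$\ol\D$; thus $H^1$ is a point. The scaling $p(z)\mapsto t^kp(z/t)$ multiplies
critical values by $t^k$. It follows that $H^k$ is a closed ball of dimension
$2k-2$, whose interior is given by all critical values being in $\D$. Put
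$H=H^d$.

\begin{lem}\label{l:extend}
Let $Z_0$ be dense in a metric space $Z$, and let every point have arbitrarily
small neighborhoods that meet $Z_0$ in connected sets. If $j:Z_0\to\poly_k$ is
continuous and $\cv\circ j$ extends continuously to $Z$, then so does $j$.
\end{lem}

\begin{proof}
The set of limit values at any point is nonempty, connected and finite.
\end{proof}

Fix a system $\De$. Draw each star $S$ by joining the points
$e^{2\pi i\theta}$, $\theta\in S$, to their barycenter by segments, and to
infinity by radial rays. This defines regions $N(S)$ as before. Let $T$ be the
union of the drawn stars and $\{|z|\ge1\}$. Here a \emph{face} means a component
of $\C\setminus T$. Faces are Jordan domains.

\begin{dfn}[Plaques]
Critical values in $T$ are \emph{pinned}. The \emph{plaque} $F(p)$ of $p\in H$
is the set of polynomials that can be joined to $p$ by a path along which the
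pinned part of $\cv$ is constant.
\end{dfn}

Let $H_m\subset H$ consist of the polynomials with exactly $m$ unpinned critical
values, counted with multiplicity. Fix a center in each face, and let
$B_m\subset H_m$ consist of the polynomials whose unpinned critical values are at
the centers. The set $B_m$ is compact and semialgebraic, hence locally connected.

\begin{lem}\label{l:plaque}
The closure of a union of plaques is a union of plaques. Each plaque in $H_m$
contains exactly one point of $B_m$. The space
$$\E=\{(b,p)\mid b\in B_m,\ p\in\ol{F(b)}\}$$
is a locally trivial bundle over $B_m$. Its fiber $\ol{F(b)}$ is a closed
$2m$-ball with interior $F(b)$. It is the product of the balls $H^{\deg U}$,
where $U$ runs over the components of the $b$-preimages of the faces.
\end{lem}

\begin{proof}
Let $b_0\in B_m$. For each face $V$, choose a point $y_V$ inside a circular arc
of $\partial V$ that is not a critical value of $b_0$. Identify $\ol V$ with
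$\ol\D$, preserving orientation, so that the center is $0$ and $y_V=1$. For $b$
near $b_0$, the components $U$ of $b^{-1}(V)$ are Jordan domains of constant
degrees. Mark a preimage of $y_V$ on each $\partial U$, continuously in $b$.

By Riemann's existence theorem, a marked branched covering of degree $k$ of
$\ol\D$ by a closed disk is the same as an interior point of $H^k$. Given
interior points $u=(u_U)$, replace each covering $\ol U\to\ol V$ by $u_U$ and
uniformize, keeping the directions at infinity. This \emph{regluing} gives a
polynomial $j(b,u)$ that depends continuously on $(b,u)$. Along a path in a
plaque the covering over $T$ does not change, so $j(b,\cdot)$ is a bijection onto
$F(b)$. Only the choice $u_U=z^{\deg U}$ gives a point of $B_m$. By Lemma
\ref{l:extend}, $j$ extends continuously to the closed product of balls. The
boundary goes to polynomials with fewer than $m$ unpinned values.

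We check that $p=j(b,u)$ still determines $u$. In the limit we have a map
$$\iota:u_U^{-1}(\ol\D)\to p^{-1}(\ol V)$$
over $\ol\D=\ol V$. Its domain is a tree of closed disks, and it is injective
over the open face. If $\iota$ identified two points, its image would contain a
Jordan curve surrounding points outside $p^{-1}(\ol V)$. This is impossible for a
polynomial $p$. So $\iota$ is an embedding; being a limit of embeddings, it
preserves the cyclic order of the disks at each point of contact. Take a regular
value $y\in\partial V$ of $p$ near $y_V$, and label its preimages by directions
at infinity. The labels that belong to $U$, and the marked one among them, do not
depend on $u$. The image of $\iota$ is the closure of the components of
$p^{-1}(V)$ that carry these labels. Hence $p$ determines $u_U$, and $j$ is a
local trivialization.

Finally, let $p_l\to p$ and $p'\in F(p)$. Then $p'$ is obtained from $p$ by
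regluing over compact disks in the faces. The same regluing turns $p_l$ into
polynomials in $F(p_l)$ that converge to $p'$. This proves the first claim.
\end{proof}

Say that a star $S$ \emph{lifts} for $p$ over a neighborhood of the drawn star
$\si S$ if there is a branch of $p^{-1}$ on this neighborhood that sends the
radial ray $\si\theta$ to a curve with direction $\theta$ at infinity, for all
$\theta\in S$. Let $H(\De)$ consist of all $p\in H$ for which every $S\in\De$
lifts over $N(\si S)$.

\begin{lem}\label{l:path}
The set $H(\De)$ is compact. If the number of critical values in each $N(S)$ is
constant along a path in $H$, then the path lies in $H(\De)$ or misses it. In
particular, $H(\De)$ is a union of plaques.
\end{lem}

\begin{proof}
Inverse branches form a normal family, so $H(\De)$ is closed. Along the path, the
critical values in $N=N(\si S)$ stay in a Jordan domain $\Omega\Subset N$, which
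we take to reach far out along the radial rays of $\si S$. A branch near
$\ol\Omega$ persists under perturbation, and it extends over the annulus
$N\setminus\ol\Omega$. So membership in $H(\De)$ is also open along the path.
\end{proof}

\section{Parapuzzle pieces}\label{s:para}

Fix a system $\De$ and $r>0$. For $f\in\U(\De)$ with $G(f)<dr$, put
$T_f=\De_f\cup\{G_f\ge r\}$. This set is forward invariant, contains no critical
points, and moves holomorphically with $f$.

Let $h$ be a homeomorphism of $\C$ that is conformal near infinity and
asymptotic to $az$ with $a>0$. For $p\in\poly_k$, let $h\cdot p\in\poly_k$ be the
polynomial such that $h\circ p=(h\cdot p)\circ\psi$ for a homeomorphism $\psi$ of
the same kind.

Map $T_f$ to $T$ by $e^{-r}\phi_f$ on $\{G_f\ge r\}$, and linearly in the
potential on the remaining parts of the rays. Extend this map to a homeomorphism
$\tau$ of $\C$. Any two extensions are isotopic relative to $T_f$. So, if
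$G(f)\le r$, the plaque
$$F[f]=F(\tau\cdot f)$$
is well defined. Clearly, $f\in\Sh(\De)$ if and only if $F[f]\subset H(\De)$.

\subsection{Local comparison}

A tangent vector to $\poly_d$ is a polynomial $\dot f$ of degree at most $d-2$.
Let $\xi$ be the corresponding velocity of the motion of $T_f$.

\begin{lem}\label{l:trans}
Let $c_i$ be the critical points whose values $v_i$ lie in $T_f$, and let $m_i$
be their multiplicities. Then the linear map
$$\dot f\mapsto\bigl(\dot f-\xi(v_i)\ \bmod (z-c_i)^{m_i}\bigr)_i$$
is surjective.
\end{lem}

\begin{proof}
On $T_f$ we have $\xi\circ f=\dot f+f'\xi$, and $\xi$ is bounded. Put
$x_{ik}=f^k(v_i)$ and $\delta_{ik}=(f^k)'(v_i)$. Each $v_i$ escapes or lands on a
repelling cycle, so $\delta_{ik}$ grows at least exponentially, and
$\xi(v_i)=-\sum_{k\ge0}\dot f(x_{ik})/\delta_{i,k+1}$.

A functional on the target is given by a rational function $a$ that vanishes at
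infinity and has poles only at the $c_i$, of orders at most $m_i$. Let $a_i$ be
its residues. If it annihilates the image, then
\begin{equation}\label{e:ann}
\sum_i\operatorname{Res}_{c_i}(a\dot f)+
\sum_{i,k}\frac{a_i\dot f(x_{ik})}{\delta_{i,k+1}}=0
\end{equation}
for all $\dot f$. Define meromorphic functions on $\C$ by
$$\omega(z)=\sum_{i,k}\frac{a_i}{\delta_{ik}(z-x_{ik})},\qquad
R(z)=a(z)+\sum_{i,k}\frac{a_i}{\delta_{i,k+1}(z-x_{ik})}.$$
Applying \eqref{e:ann} to $\dot f(x)=(f'(z)-f'(x))/(z-x)$ gives $\omega=f'R$. The
identity $\sum_{f(z)=w}1/(f'(z)(z-x))=1/(w-f(x))$ now yields
$$\sum_{f(z)=w}\frac{\omega(z)}{f'(z)^2}
=\sum_i\frac{a_i}{w-v_i}+\sum_{i,k}\frac{a_i}{\delta_{i,k+1}(w-x_{i,k+1})}
=\omega(w).$$
Hence $\int_\Omega|\omega|\le\int_{f^{-1}\Omega}|\omega|$ for $\Omega=\{G_f<1\}$.
The poles of $\omega$ are simple, so the integrals are finite. Since
$f^{-1}\Omega\Subset\Omega$, we get $\omega=0$ and $R=0$. No $c_i$ is among the
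points $x_{ik}$, so $a=0$.
\end{proof}

\begin{lem}\label{l:chart}
Every point $f_0$ of $\U(\De)\cap\{G\le r\}$ has a neighborhood in this set with
a homeomorphism $\kappa$ onto an open subset of $H$ such that $\kappa(f)\in F[f]$.
\end{lem}

\begin{proof}
By \cite{BR}, for $f$ near $f_0$ the motion $T_{f_0}\to T_f$ extends to a
holomorphic motion $h_f$ of $\C$. If $\tau_0$ is an extension for $f_0$ as above,
then $\tau_0\cdot(h_f^{-1}\cdot f)\in F[f]$.

Near a critical point of $f_0$ of multiplicity $m_i$, a nearby polynomial $p$
equals a unique $u_i(p)\in\poly_{m_i+1}$ composed with a local coordinate close to
a fixed one. These normal forms are holomorphic coordinates on $\poly_d$ near
$f_0$; their derivative is the reduction of $\dot f$ modulo $f_0'$. Write them as
$(u,w)$, where $u$ corresponds to the critical points with values in $T_{f_0}$.
Small changes of $w$ do not change the plaque of $\tau_0\cdot p$. A normal form is
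determined by the local branched covering, so
$u(h_f^{-1}\cdot f)=h_f^{-1}\cdot u(f)$. Denote this by $\al(f)$.

The equation $\al(f)=a$ reads $u(f)-h_f\cdot a=0$. The left side is holomorphic in
$f$ and continuous in $(f,a)$. For $a=u(f_0)$ we have
$h_f\cdot a=(z^{m_i+1}+h_f(v_i))_i$. So its derivative in $f$ at $f_0$ is
surjective, by Lemma \ref{l:trans}. Choose a linear map $\ell$ that completes this
derivative to an isomorphism. By the implicit function theorem with the
continuous parameter $a$, the map $f\mapsto(\al(f),\ell(f-f_0))$ is a local
homeomorphism. Let $p$ be the polynomial with coordinates
$(\al(f),w(f_0)+\ell(f-f_0))$, and put $\kappa(f)=\tau_0\cdot p$.
\end{proof}

\subsection{Global comparison}

We need two topological theorems. The first says that a proper map which is,
locally in its domain, a projection from the product of an open subset of the
base and a manifold with boundary, is a locally trivial bundle
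\cite[Section 6]{Sie}. The second is the generalized Schoenflies theorem together
with the existence of collars \cite{Br1,Br2}. It says that a compact connected
$N$-manifold, $N\ge2$, whose boundary is a sphere and whose interior embeds in
$\R^N$, is a closed ball.

\begin{lem}\label{l:empty}
Let $\De=\varnothing$ and let $F\subset H_m$ be a plaque. Then
$\{f\mid F[f]=F\}$ is homeomorphic to $\R^{2m}$.
\end{lem}

\begin{proof}
We let $r$ tend to infinity. Put $t=e^{-r/d}$ and write $f(z)=t^{-d}p(tz)$. In the
plane of critical values of $p$, the set $T_f$ is $\{|\be_{t,p}|\ge1\}$, where
$\be_{t,p}(w)=t^d\phi_f(t^{-d}w)$. The product formula for $\phi_f$ shows that
$\be_{t,p}$ extends holomorphically to $t=0$, with $\be_{0,p}(w)=w$. So plaques
$F[t,p]$ are defined for $t\in[0,t_0]$, and $F[0,p]=F(p)$.

Lemma \ref{l:chart} holds with $t$ as an extra parameter. At $t=0$ we have
$\xi=0$, and Lemma \ref{l:trans} reduces to interpolation. The critical values of
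$p$ are bounded by $2$ (Koebe), so $p$ ranges over a bounded set. Therefore
$\{(t,p)\mid F[t,p]\subset\ol F\}$ is compact and is locally isomorphic over
$[0,t_0]$ to $[0,t_0]\times\ol F$. It is thus a bundle, and its fiber at $t=0$ is
the ball $\ol F$.
\end{proof}

\begin{thm}\label{t:compare}
There is a homeomorphism $\Psi$ from $\Sh(\De)\cap\{G\le r\}$ onto an open and
closed subset of $H(\De)$ such that $\Psi(f)\in F[f]$ for all $f$.
\end{thm}

\begin{proof}
All polynomials $f$ below lie in $\Sh(\De)\cap\{G\le r\}$, which is compact by
Theorem \ref{t:closed}. Use induction on $m$. Assume that $\Psi$ is defined on the
polynomials with fewer than $m$ unpinned values, and that its image is open and
closed in the corresponding part of $H(\De)$. Put
$$B=B_m\cap H(\De),\qquad \tilde F_b=\{f\mid F[f]\subset\ol{F(b)}\},\qquad
\tilde\E=\{(b,f)\mid b\in B,\ f\in\tilde F_b\}.$$
By Lemmas \ref{l:plaque} and \ref{l:chart}, the space $\tilde\E$ is compact and is
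locally isomorphic to $\E$ over $B$. Hence it is a bundle of compact
$2m$-manifolds with boundary. The interior of $\tilde F_b$ is given by
$F[f]=F(b)$. The set $B'$ of points with nonempty fiber is open and closed in $B$.

We claim that $\tilde F_b$ is a ball for $b\in B'$. Move each pinned critical
value of $b$ in $\D$ along its star to the unit circle, and keep the other values
fixed. Lift this path to $H$. By Lemma \ref{l:path}, the lift stays in $B$. So we
may assume that all pinned values of $b$ are on the circle. Then $F(b)$ lies in a
plaque of the same dimension for the empty system. By Lemma \ref{l:empty}, the
interior of $\tilde F_b$ embeds in $\R^{2m}$. For $m=0$ this proves the claim. For
$m\ge1$ it shows that every component of $\tilde F_b$ has nonempty boundary. By
induction, $\Psi$ maps $\partial\tilde F_b$ onto an open and closed subset of the
sphere $\partial\ol{F(b)}$, hence onto the whole sphere. The Schoenflies theorem
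proves the claim.

Thus $\tilde\E$ and $\E$ are ball bundles over $B'$, and $\Psi$ identifies their
boundary bundles. The homeomorphisms of fibers that extend this identification
form a bundle over $B'$. Its fiber is contractible by Alexander's trick, so it has
a section. The section extends $\Psi$ to the polynomials with $m$ unpinned values.
The extension is injective, and it is continuous because $\tilde\E$ is compact.
The complement of its image is the union of the previous complement and the sets
$\ol{F(b)}$ with $b\in B\setminus B'$. This union is closed, which completes the
induction.
\end{proof}

Let $f\in\Cc_d\cap\Sh(\De)$ have no critical values on $\De_f$. The preimages of
the stars of $\De$ under $f$ form a system $\De^{-1}\supset\De$. The set
$\U(\De^{-1})\cap\{G<r\}$ is the \emph{parapuzzle piece} of $f$.

\begin{cor}\label{c:ball}
This parapuzzle piece is the interior of a closed ball of dimension $2d-2$, and
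$\Psi$ maps this ball onto $\ol{F[f]}$.
\end{cor}

\begin{proof}
Two polynomials without pinned values differ by regluing if and only if the stars
lift for them in the same pattern. So the piece is $\Psi^{-1}(F[f])$. The ball
$\ol{F[f]}\subset H(\De)$ is connected and meets the image of $\Psi$, hence lies
in it.
\end{proof}

For $\De=\varnothing$ we recover the theorem of \cite{BH,Lav} that $\{G\le r\}$ is
a ball with boundary $\{G=r\}$.

\section{The model}\label{s:model}

Let $f\in\Cc_d$. By Lemma \ref{l:exist}, any finite subset of $\La^\circ(f)$ lies
in $\De=\si\Ga$ for some guarded $\Ga\subset\La^\circ(f)$. Then
$\De^{-1}\supset\Ga$ is guarded too. So we can choose an \emph{exhaustion} for
$f$, that is, systems $\De_k$ such that
$$\De_k^{-1}\text{ is guarded},\qquad \De_k^{-1}\subset\De_{k+1},\qquad
\bigcup_k\De_k=\La^\circ(f).$$
Let $Q_k(r)$ be the closed ball given by Corollary \ref{c:ball} for $\De_k$.

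\begin{thm}\label{t:cellular}
The set $\{g\in\Cc_d\mid\La(g)\supset\La(f)\}$ equals $\bigcap_kQ_k(1/k)$ and is
cellular.
\end{thm}

\begin{proof}
We have $Q_{k+1}(r)\subset\Sh(\De_{k+1})\subset\U(\De_k^{-1})$, so each ball lies
in the interior of the previous one. If $\La(g)\supset\La(f)$, then $g$ lies in
all balls by Lemma \ref{l:guard}(1). The converse is Lemma \ref{l:contain}.
\end{proof}

The \emph{stretching ray} \cite{BH} of $f\in\poly_d$ is a path $f_t$, $0<t\le1$,
with $f_1=f$ and $G(f_t)=tG(f)$. All $f_t$ are conjugate to $f$ by homeomorphisms
that preserve the angles of rays. So the sets $\U(\De)$ and $\Sh(\De)$ are
invariant under stretching. Let $\acc(f)\subset\Cc_d$ be the set of limit points
as $t\to0$. For $f\in\Cc_d$ it is $\{f\}$.

\begin{thm}\label{t:usc}
The space $X_d$ is compact and metrizable. The map $\pi$ is constant on each
$\acc(f)$, and the resulting extension $\hat\pi:\poly_d\to X_d$ is continuous.
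\end{thm}

\begin{proof}
Let $f_l\to f$ and $g_l\to g$ in $\poly_d$. Denote by a prime an arbitrary point
of the corresponding limit set. We show that if $\La(f_l')=\La(g_l')$ for all $l$,
then $\La(f')=\La(g')$. This implies that the partition of $\Cc_d$ into fibers is
upper semicontinuous, that $\hat\pi$ is well defined, and that $\hat\pi$ is
continuous.

Take an exhaustion for $f'$ and fix $k$. The open set $\U(\De_{k+1}^{-1})$
contains $f'$, hence $f$, hence $f_l$ for large $l$. Its closure contains $f'_l$.
By Lemma \ref{l:guard}(4),
$$\De_k^{-1}\subset\De_{k+1}\subset\La(f_l')=\La(g_l').$$
So $g'_l$, and with it $g_l$, lies in $\U(\De_k^{-1})\subset\Sh(\De_k)$. By
Theorem \ref{t:closed}, both $g$ and $g'$ lie in $\Sh(\De_k)$. Lemma
\ref{l:contain} gives $\La(f')\subset\La(g')$. The other inclusion holds by
symmetry.
\end{proof}

\begin{cor}\label{c:comb}
A sequence $\La_l$ converges to $\La$ in $X_d$ if and only if every guarded system
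$\Ga$ has the following two properties. If $\Ga\subset\La$, then $\Ga\subset\La_l$
for all large $l$. If $\Ga\subset\La_l$ for infinitely many $l$, then
$\si\Ga\subset\La$.
\end{cor}

\begin{proof}
The conditions are necessary by Lemma \ref{l:guard}(4). If they hold and $\La'$ is
a limit point, apply them to exhaustions for $\La$ and for $\La'$. Lemma
\ref{l:contain} then gives $\La=\La'$.
\end{proof}

\begin{remark}\label{r:botw}
Let $f\in\Cc_3$ be non-central in the sense of \cite{BOTW}. By
\cite[Section 6]{BOTW}, its minimal lamination is perfect, has infinitely many
periodic gap-leaves, and is the closure of the pullbacks of any one of them. Choose
one that is repelling and shares no edge with an infinite gap. Its grand orbit is a
web of $f$, and this web determines $\eta_3(f)$. Hence $\eta_3$ factors through
$\pi$. We do not use this below.
\end{remark}

\section{The fibers are cell-like}\label{s:fibers}

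Fix $f\in\Cc_d$ and an exhaustion $\De_k$ for it. Write $\La=\La(f)$,
$\La^\circ=\La^\circ(f)$, and
$$\Phi=\pi^{-1}(\La),\qquad \hat\Phi=\{g\in\Cc_d\mid\La(g)\supset\La\}.$$
We will obtain $\Phi$ from $\hat\Phi$ by removing sets $\U(\Ga)$ for suitable
systems $\Ga$.

\subsection{Reduced systems}

Let $g\in\hat\Phi$. Call the classes in $\La(g)\setminus\La$ \emph{new}. Let $E$ be
a side of a new class $S$. Let $E_k$ be the closure of the set of angles of $E$
that lie in the same face of $\De_k$ as $S$. The \emph{trace} of $E$ is
$\tr E=\bigcap_kE_k$. Say that $E$ \emph{sees} a star if that star lies in
$E\cap\tr E$. Call $E$ \emph{inner} if $\La^\circ$ does not approach it, and
\emph{regular} if $\si$ is injective on some $E_k$. These notions depend only on
the arc $E$ and on $\La$. For $S\in\La^\circ(g)$ they have the following
properties.

\begin{enumerate}
\item[(a)] The side $E$ is inner if and only if $\si_*E$ is. This follows from
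Lemma \ref{l:pull}.
\item[(b)] If $E$ is not inner, then it is regular and sees no star. Indeed, $E_k$
shrinks to the endpoints of $E$.
\item[(c)] If $E$ is inner, then $\tr E$ is infinite. Indeed, $\La(g)$ approaches
$E$, and a class that separates $S$ from a parallel chord itself contains a closer
parallel chord.
\item[(d)] If $E$ is regular, then $\si$ maps $\tr E$ injectively into
$\tr\si_*E$. Indeed, for large $k$ the map $g$ is injective on the closed region
with angles $E_{k+1}$, by Lemma \ref{l:region}. So the image of this region does
not cross the two rays bounding $\si_*E$. It does not cross $\De_k$ either.
\end{enumerate}

\begin{dfn}
A nonempty system $\Ga\subset\La^\circ(g)$ of new classes is \emph{reduced} if
\begin{enumerate}
\item[(R1)] each of its stars has at least two inner sides;
\item[(R2)] the system $\Ga\cup\De_k^{-1}$ is guarded for large $k$;
\item[(R3)] each star in $\Ga\setminus\si\Ga$ has a side that is not regular and
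another side that sees a star of $\si\Ga$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{l:reduced}
Every $g\in\hat\Phi\setminus\Phi$ realizes a reduced system.
\end{lem}

\begin{proof}
Since $\La$ is a union of grand orbits, there is a new periodic class $S$. Suppose
that $\La^\circ$ approaches all its sides. Then $S$ is a class of $f$, as in the
proof of Lemma \ref{l:contain}. By Lemma \ref{l:pull}, a single web of $f$
approaches these sides. Adding the grand orbit of $S$ to that web gives
$S\in\La$, a contradiction. So $S$ has an inner side.

Take a free web $D$ of $g$ approaching this side. Let $D^*$ consist of the classes
in $D$ with at least two inner sides. They are new, and $D^*$ is a union of grand
orbits. If a class in $D$ has a sufficiently close chord parallel to an inner side
$E$, then it has two sides whose endpoints form such chords. Both are inner. So
$D^*$ approaches every inner side that $D$ approaches, and in particular it is
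nonempty. Choose a free web $D'\subset\La^\circ$ approaching the remaining periodic
sides in $D^*$. Then $D^*\cup D'$ is a free web of $g$. By Lemma \ref{l:exist}, it
contains a guarded system that meets $D^*$. The part $\Ga$ of this system in $D^*$
satisfies (R1) and (R2).

Delete stars of $\Ga\setminus\si\Ga$, one at a time, as long as (R2) survives. Let
$M\in\Ga\setminus\si\Ga$ in the final system. Since $M$ cannot be deleted, Lemma
\ref{l:region} gives a star $S'\in\si\Ga$ and a critical point $c$ of $g$ that are
separated by $M$ but by no class in $\La^\circ$. The side of $M$ facing $c$ is not
regular, and the side facing $S'$ sees it.
\end{proof}

A \emph{characteristic side} of a reduced system $\Ga$ is a side $\si_*E$, where
$E$ is a nonregular side of a star of $\Ga$. It is inner by (a) and (b).

\begin{lem}\label{l:order}
Any finite family of reduced systems, possibly of different polynomials, can be
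numbered as $\Ga_1,\dots,\Ga_s$ so that each $\Ga_j$ has a characteristic side
$E^j$ that sees no star of $\si\Ga_1\cup\dots\cup\si\Ga_j$.
\end{lem}

\begin{proof}
Consider the finite set of all inner sides in these systems. Write $E'\prec E$ if
$\tr E'\subsetneq\tr E$, or if some $\si^i$ with $i\ge1$ maps $\tr E'$ injectively
into $\tr E$. This relation is transitive. It is irreflexive by (c), because a
compact set $A$ that $\si^i$ maps injectively into itself is finite. Indeed,
$\bigcap_l\si^{il}A$ is finite by \cite[Lemma 18.8]{Mil}. By expansion, every orbit
in $A$ enters this finite set. By injectivity, it starts there.

Each system has a characteristic side. Otherwise (d), applied around a cycle of
inner sides, would give $E\prec E$.

We claim that \emph{if $E$ sees a star of $\si\Ga$, then some characteristic side
of $\Ga$ precedes $E$}. Let $E$ be a minimal counterexample, and let it see
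$S\in\si\Ga$. All sides of $S$ but one lie in $E$. Call these, and their iterated
preimages among the sides of $\Ga$, \emph{low}. The inner low sides of $S$ precede
$E$, so they are not characteristic. Their preimages are therefore regular, and
precede $E$ by (d). By induction, all inner low sides precede $E$, and all
preimages of low sides are regular. If $S$ were periodic, an inner low side, which
exists by (R1), would precede itself. So $S$ has an iterated preimage
$M\in\Ga\setminus\si\Ga$. All sides of $M$ but one are low and regular. By (R3),
one of these sees a star of $\si\Ga$. This side is inner and precedes $E$, so it is
a smaller counterexample. The claim follows.

Extend $\prec$ to a linear order, and take the least characteristic side of each
system. Number the systems so that these sides satisfy $E^1\ge\dots\ge E^s$. The
claim gives the lemma.
\end{proof}

\subsection{Removing wakes}

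Let $\Ga_j$ and $E^j$ be as in Lemma \ref{l:order}, and let $S_j\in\si\Ga_j$ be the
star with side $E^j$. Take $k$ so large that (R2) holds for all $\Ga_j$, and that no
star of $\si\Ga_i$ with $i\le j$ lies both in $E^j$ and in the face of $\De_k$
containing $S_j$. Fix $r>0$ and put
$$Q=Q_k(r),\qquad W_j=Q\cap\U(\Ga_j),\qquad \partial W_j=\ol W_j\setminus W_j.$$
By Lemma \ref{l:guard}(3), the vertices of $\Ga_j$ differ from those of $\De_k$ on
$W_j$. So $W_j$ lies in the closure of $\U(\Ga_j\cup\De_k^{-1})$, and
\begin{equation}\label{e:closure}
\ol W_j\subset\ol{\U(\Ga_j\cup\De_k^{-1})}\subset\Sh(\si\Ga_j\cup\De_k).
\end{equation}
A \emph{$j$-block} is a set $Q\cap Z_1\cap\dots\cap Z_j$, where each $Z_i$ is one
of $Q$, $\ol W_i$, $\partial W_i$.

\begin{lem}\label{l:collapse}
If $Z$ is a $(j-1)$-block, then the inclusion
$Z\cap\partial W_j\subset Z\cap\ol W_j$ is a homotopy equivalence.
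\end{lem}

\begin{proof}
Assume that $Z\cap\ol W_j\ne\varnothing$. Let $I$ consist of $j$ and all $i<j$ with
$Z_i\ne Q$, and put $\De=\De_k\cup\bigcup_{i\in I}\si\Ga_i$. By \eqref{e:closure}
and Lemma \ref{l:guard}(3), two stars of $\De$ that share a vertex for a polynomial
in $Z\cap\ol W_j$ are equal. So $\De$ is a system, and
$Z\cap\ol W_j\subset\Sh(\De)$.

We pass to the Hurwitz space. Let $F$ be the plaque of $f$ for $\De_k$. For
$i\in I$, let $W_i'$ consist of all $p\in\ol F$ for which every $M\in\Ga_i$ lifts
over some neighborhood of $\si M$. It is open in $\ol F$. The sets $\ol F$, $W'_i$,
$\ol{W_i'}$ and $\partial W_i'$ are unions of plaques for $\De$. By Corollary
\ref{c:ball} and Lemma \ref{l:chart}, a polynomial $g\in\U(\De)\cap\{G\le r\}$ lies
in $Q$, $W_i$, $\ol W_i$ or $\partial W_i$ exactly when its plaque for $\De$ lies in
the corresponding set. Let $Z'$ be the block corresponding to $Z$. By Theorem
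\ref{t:compare}, our pair is homeomorphic to an open and closed part of the pair
$(Z'\cap\ol{W_j'},\,Z'\cap\partial W_j')$. It suffices to find a homotopy $R_t$ of
$\ol F$, starting at the identity, that preserves $\ol{W_i'}$ and $\partial W_i'$
for all $i\in I$ and satisfies $R_1(\ol F)\cap W_j'=\varnothing$.

Let $V\subset\D$ be the face of $\De_k$ containing the vertex of $S_j$. The two
segments of $S_j$ that bound $E^j$ form a crosscut $L$ of $V$. Let $V'$ be the
component of $V\setminus L$ on the side $E^j$. By the choice of $k$, no star of
$\si\Ga_i$, $i\in I$, meets $\ol{V'}\setminus L$. View $\ol V$ as a round disk, $L$
as its horizontal diameter, and $V'$ as its upper half. Let $\rho_t$ be the identity
on the lower half and $(x,y)\mapsto(x,(1-t)y)$ on the upper half. For $t<1$ this
extends to a compactly supported isotopy of the plane. By Lemma \ref{l:plaque},
$\ol F$ is a product of balls $H^{\deg U}$. Let $R_t$ act by $\rho_t$ on the factors
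over $V$ and trivially on the others. By Lemma \ref{l:extend}, $R_t$ extends
continuously to $t=1$.

For $t<1$, the critical values on the stars of $\si\Ga_i$ do not move, and no other
value reaches these stars. As in Lemma \ref{l:path}, it follows that $R_t$ preserves
$W'_i$ and its complement. Hence $R_t$ preserves $\ol{W_i'}$ and $\partial W_i'$ for
all $t\le1$.

Let $E^j=\si_*E$, where $E$ is a nonregular side of $M\in\Ga_j$. If $p\in F$, then
$R_1(p)\in F$ has no critical values in $\ol{V'}\setminus L$. If $R_1(p)$ belonged
to $W_j'$, the branch that lifts $M$ would extend over $\ol{V'}$. Its image would be
the whole part, on the side $E$, of the closed face of $\De_k^{-1}$ containing $M$.
Then $\si$ would be injective on $E_{k+1}$, a contradiction. So $R_1(F)$ misses the
open set $W_j'$, and so does $R_1(\ol F)$.
\end{proof}

\begin{lem}\label{l:remove}
The set $Q\setminus(W_1\cup\dots\cup W_s)$ is cell-like.
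\end{lem}

\begin{proof}
Call an inclusion $A\subset B$ of compacta an \emph{equivalence} if, for every ANR
$Y$, the restriction map $C(B,Y)\to C(A,Y)$ is a weak homotopy equivalence. Homotopy
equivalences are equivalences, and the two-out-of-three rule holds. Restriction maps
are fibrations by the homotopy extension theorem. Hence, if $A\cap B\subset B$ is an
equivalence, then so is $A\subset A\cup B$.

We show by downward induction on $j$ that $Z\setminus\bigcup_{i>j}W_i\subset Z$ is an
equivalence for every $j$-block $Z$. This is trivial for $j=s$. Assume it for $j$.
Let $Z$ be a $(j-1)$-block, and put $Z^*=Z\setminus\bigcup_{i>j}W_i$. The sets $Z$,
$Z\cap\ol W_j$ and $Z\cap\partial W_j$ are $j$-blocks. By the hypothesis and Lemma
\ref{l:collapse}, the inclusion $Z^*\cap\partial W_j\subset Z^*\cap\ol W_j$ is an
equivalence. Therefore so are $Z^*\setminus W_j\subset Z^*$ and $Z^*\subset Z$. This
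completes the step. For $j=0$ the lemma follows, since $Q$ is a ball.
\end{proof}

\begin{thm}\label{t:cell}
The fiber $\Phi$ is cell-like. It has a basis of cell-like neighborhoods in $\Cc_d$
of the form
\begin{equation}\label{e:P}
P=\bigcap_{r>0}Q_k(r)\setminus\bigl(\U(\Ga_1)\cup\dots\cup\U(\Ga_s)\bigr).
\end{equation}
\end{thm}

\begin{proof}
Let $O\supset\Phi$ be open. By Lemma \ref{l:reduced}, the compact set
$\hat\Phi\setminus O$ is covered by finitely many sets $\U(\Ga_j)$ with $\Ga_j$
reduced. By Theorem \ref{t:cellular}, $P\subset O$ for large $k$. A decreasing
intersection of cell-like compacta is cell-like, so $P$ is cell-like by Lemma
\ref{l:remove}. The fiber $\Phi$ lies in the open set $\U(\De_k^{-1})$. It misses
each $\ol W_j$, because polynomials in $\Cc_d\cap\ol W_j$ have new classes by
\eqref{e:closure} and Lemma \ref{l:guard}(4). So $P$ is a neighborhood of $\Phi$.
Finally, $\Phi$ is a decreasing intersection of such sets $P$.
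\end{proof}

\section{Main Theorem}\label{s:main}

Cell-like maps can raise dimension, so it remains to compute $\dim X_d$. Put
$n=d-1$. We use three facts about separable metric spaces \cite{Eng}. A countable
union of zero-dimensional $F_\sigma$ subsets is zero-dimensional. A union of $n+1$
zero-dimensional subsets has dimension at most $n$. In a space of dimension less than
$n$, any $n$ pairs of disjoint closed sets have separators with empty intersection.

\begin{lem}\label{l:upper}
We have $\dim X_d\le n$.
\end{lem}

\begin{proof}
A critical class has a multiplicity, namely the degree of $\si$ on it minus one. For
$0\le\nu\le n$, let $Y_\nu$ consist of all $\La\in X_d$ whose critical classes have
total multiplicity $\nu$. It suffices to show that $\dim Y_\nu\le0$. For a finite
family $C$ of stars, let $X_C$ consist of all $\La$ whose critical classes are
exactly the members of $C$. Then $Y_\nu$ is a countable union of sets $X_C$.

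First we show that $X_C$ is an $F_\sigma$ in $Y_\nu$. For a periodic star $S_0$, the
set of $f\in\Cc_d$ with $S_0\in\La(f)$ is open, by Lemmas \ref{l:exist} and
\ref{l:guard}(4). On this set the vertex of $S_0$ is repelling, so the landing points
of all iterated preimages of its rays depend continuously on $f$ \cite{DH}. Hence,
for any star $S$, the set of $f$ with $S\in\La(f)$ is locally closed. Its image in
$X_d$ is $\sigma$-compact. The set $X_C$ is the intersection of $Y_\nu$ with these
images for $S\in C$.

Next we show that $\dim X_C\le0$. Let $\La\in X_C$, and take a neighborhood
\eqref{e:P} of its fiber. Let $\Ga$ be $\De_k^{-1}$ or one of the systems
$\Ga_j\cup\De_k^{-1}$. The set $O_\Ga=\{\La'\mid\Ga\subset\La'\}$ is open. We claim
that $O_\Ga\cap X_C$ is closed in $X_C$. Let $g\in\Cc_d\cap\ol{\U(\Ga)}$ and
$\La(g)\in X_C$. Then $\si\Ga\subset\La(g)$. The images of the stars in $C$ belong to
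$\La\setminus\La^\circ$, which is disjoint from $\si\Ga$. So no critical value of $g$
is a vertex of $\si\Ga$. The pattern of preimages of $\si\Ga$ is then constant near
$g$, and $g\in\U(\Ga)$. This proves the claim. Thus
$$O_{\De_k^{-1}}\setminus\bigcup_jO_{\Ga_j\cup\De_k^{-1}}$$
meets $X_C$ in an open and closed set. This set contains $\La$ and lies in $\pi(P)$,
which is arbitrarily small.
\end{proof}

\begin{lem}\label{l:lower}
We have $\dim X_d\ge n$.
\end{lem}

\begin{proof}
Start with the Chebyshev polynomial, whose Julia set is $[-2,2]$. The grand orbit of
any periodic point in $(-2,2)$ gives a free web. For large $k$, the $n$ critical
points lie in distinct faces of $\De_k^{-1}$, no two of which share a boundary star.
By Corollary \ref{c:ball}, the ball $Q_k(r)$ contains a polynomial $f$ for which each
critical value has moved to a vertex on the boundary of its face. Then $f\in\Cc_d$,
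and $f$ has $n$ distinct critical points. They are vertices of classes in $\La(f)$,
by Lemma \ref{l:guard}(4).

Now take an exhaustion for $f$ and a large $k$. By Lemma \ref{l:free}, the critical
points lie in distinct faces $U_1,\dots,U_n$ of $\De_k^{-1}$, and each $V_i=f(U_i)$
has two distinct boundary stars $S_i^+$ and $S_i^-$. The closed plaque of $f$ is a
product of $n$ closed faces, with the critical values as coordinates. Join $S_i^+$ to
$S_i^-$ by an arc in the $i$-th face. Through $\Psi$, the product of these arcs gives
an $n$-cube in $Q_k(r)$.

Four boundary rays of $U_i$ map to rays of $S_i^\pm$. Let $A_i^\pm$ be the closed set
of all $g\in\Cc_d\cap\ol{\U(\De_k^{-1})}$ for which these four rays land together.
They then belong to one class in $\La(g)$. The two quadruples are linked and have
different image classes, so $\pi(A_i^+)\cap\pi(A_i^-)=\varnothing$. On the facet of
the cube where the $i$-th value lies on $S_i^\pm$, the four rays are joined in one
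component of the preimage of $S_i^\pm$. This is a closed condition. Hence, as
$r\to0$, this facet accumulates only in $A_i^\pm$.

If $\dim X_d<n$, there are continuous functions $u_1,\dots,u_n$ on $X_d$ without a
common zero such that $\pm u_i>0$ on $\pi(A_i^\pm)$. For small $r$, the function
$u_i\circ\hat\pi$ has opposite signs on the $i$-th pair of opposite facets. By the
Poincar\'e--Miranda theorem these functions have a common zero, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Claim (2) is Theorem \ref{t:cell}, and claim (3) is Theorem \ref{t:cellular}. By
Lemmas \ref{l:upper} and \ref{l:lower}, $\dim X_d=d-1$.

Let $Y$ be the quotient of $\poly_d$ in which each fiber of $\pi$ is collapsed to a
point. By Theorem \ref{t:usc}, $Y$ is metrizable and the quotient map is proper. The
space $Y$ is the union of $X_d$ and $\poly_d\setminus\Cc_d$, so it is
finite-dimensional. Lacher \cite{Lac} proved that a finite-dimensional Hausdorff image
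of a Euclidean neighborhood retract under a proper cell-like map is again such a
retract, and that the map is a homotopy equivalence. Hence $Y$ is a contractible ANR,
that is, an absolute retract. The map $\hat\pi$ descends to a retraction $Y\to X_d$.
This proves (1).

By the Vietoris--Begle theorem, every nonempty open subset of $Y$ has nonzero
compactly supported cohomology in degree $2d-2$. Since $\dim X_d<2d-2$, the set $X_d$
is nowhere dense in $Y$. So $\hat\pi(\poly_d\setminus\Cc_d)$ is dense in $X_d$. As
$\hat\pi$ is invariant under stretching, this set equals the compact set
$\hat\pi(\{G=r\})$. Together with Theorem \ref{t:usc}, this proves (4).
\end{proof}

\begin{thebibliography}{BOTW}

\bibitem[BR]{BR} L. Bers, H. Royden, \emph{Holomorphic families of injections}, Acta Math. 157 (1986).

\bibitem[BOPT]{BOPT} A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin, \emph{Laminational models for some spaces of polynomials of any degree}, arXiv:1401.5123.

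\bibitem[BOTW]{BOTW} A. Blokh, L. Oversteegen, V. Timorin, Y. Wang, \emph{A model of the cubic connectedness locus}, arXiv:2304.11516.

\bibitem[BH]{BH} B. Branner, J. Hubbard, \emph{The iteration of cubic polynomials I}, Acta Math. 160 (1988).

\bibitem[Br1]{Br1} M. Brown, \emph{A proof of the generalized Schoenflies theorem}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[Br2]{Br2} M. Brown, \emph{Locally flat imbeddings of topological manifolds}, Ann. of Math. 75 (1962).

\bibitem[DP]{DP} L. DeMarco, K. Pilgrim, \emph{Critical heights on the moduli space of polynomials}, arXiv:0912.0505.

\bibitem[DH]{DH} A. Douady, J. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. Orsay (1984--85).

\bibitem[DM]{DM} M. Dougherty, J. McCammond, \emph{Geometric combinatorics of polynomials II: polynomials and cell structures}, arXiv:2410.03047.

\bibitem[Eng]{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

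\bibitem[Eps]{Eps} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, Stony Brook IMS preprint (1999).

\bibitem[GP]{GP} N. Gao, W. Peng, \emph{Local connectivity and rigidity of complex polynomials}, arXiv:2612.49748.

\bibitem[GZ]{GZ} Y. Gao, J. Zeng, \emph{Polynomials in molecules}, arXiv:2601.18605.

\bibitem[GM]{GM} L. Goldberg, J. Milnor, \emph{Fixed points of polynomial maps II}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem[Hen]{Hen} C. Henriksen, \emph{The combinatorial rigidity conjecture is false for cubic polynomials}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[Hub]{Hub} J. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in: Topological methods in modern mathematics, Publish or Perish, 1993.

\bibitem[Ino]{Ino} H. Inou, \emph{Combinatorics and topology of straightening maps II: discontinuity}, preprint (2009).

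\bibitem[IK]{IK} H. Inou, J. Kiwi, \emph{Combinatorics and topology of straightening maps I: compactness and bijectivity}, Adv. Math. 231 (2012).

\bibitem[Ki1]{Kiw01} J. Kiwi, \emph{Rational laminations of complex polynomials}, Contemp. Math. 269 (2001).

\bibitem[Ki2]{Kiw05} J. Kiwi, \emph{Combinatorial continuity in complex polynomial dynamics}, Proc. London Math. Soc. 91 (2005).

\bibitem[KvS]{KvS} O. Kozlovski, S. van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. 99 (2009).

\bibitem[Lac]{Lac} R. Lacher, \emph{Cell-like mappings I}, Pacific J. Math. 30 (1969).

\bibitem[Lav]{Lav} P. Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, thesis, Orsay, 1989.

\bibitem[Lev]{Lev} G. Levin, \emph{Perturbations of weakly expanding critical orbits}, arXiv:1111.6270.

\bibitem[LP]{LP} Y. Luo, I. Park, \emph{Polynomials with core entropy zero}, preprint (2022).

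\bibitem[Mil]{Mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[SW]{SW} W. Shen, Y. Wang, \emph{Primitive tuning via quasiconformal surgery}, Israel J. Math. 245 (2021).

\bibitem[Sie]{Sie} L. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).

\bibitem[Thu]{Thu} W. Thurston, \emph{On the geometry and dynamics of iterated rational maps}, in: Complex dynamics: families and friends, A K Peters, 2009.

\end{thebibliography}

\end{document}
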